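# The Gradient Correction to the Correlation Energy of the High-Density Electron Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the second-order gradient expansion of density functional theory from the many-body Coulomb Hamiltonian at high density. The electron density varies slowly on the scale of the screening length, and the temperature is positive but small compared with the plasma frequency. We prove matching upper and lower bounds for the exact density functional and find its exchange-correlation gradient coefficient as an explicit integral. The value is the sum of Sham's exchange coefficient and the correlation coefficient predicted by Ma and Brueckner in 1968.

**Contents.** 1 Introduction · 2 Extraction of the Correlation Energy by Gaussian Integration · 3 Removal of the Energy Cutoff · 4 Expansion of the Exchange and Correlation Terms · 5 Fixing the Density · A Appendix

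## 1 Introduction

The uniform electron gas matters in applications because real electron systems are locally close to it. Its correlation energy at high density was computed by Gell-Mann and Brueckner [GB]. Hohenberg and Kohn [HK] proposed to treat inhomogeneity by an expansion in gradients. In atomic units, the least energy of a state with slowly varying density $\rho$ should be
$$
D(\rho)+\int f(\rho)+\frac1{72}\int\frac{|\nabla\rho|^2}{\rho}+C_{\rm xc}\int\frac{|\nabla\rho|^2}{\rho^{4/3}}+\dots,\tag{1.1}
$$
where $D$ is the Hartree energy and $f$ is the energy density of the uniform gas. The coefficient $1/72$ is a one-body quantity, found by Kirzhnits [Ki]. The coefficient $C_{\rm xc}$ requires the many-body problem. By summing diagrams at high density, Ma and Brueckner [MB] obtained the correlation contribution $0.004235$. It is the gradient coefficient of the PBE functional [PBE]. Sham [Sh] obtained the exchange contribution
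$$
C_{\rm x}=-\frac{7}{432\pi(3\pi^2)^{1/3}}=-0.001667\ldots
$$

These computations exchange limits that do not commute. Calculations with an unscreened interaction give $\frac{10}7C_{\rm x}$ in place of $C_{\rm x}$ [AK, EV], and the value of Ma and Brueckner has been questioned for the same reason [KT]. It is believed that the two original values should be added [To]. The matter is still debated: Benites, Rosado and Manousakis [BRM] argue that only the sum is independent of the infrared regularization, while Perdew et al. [P+] defend a separate expansion for exchange.

Rigorous work on the correlation energy has concentrated on the uniform gas. Graf and Solovej [GS] established the exchange term. In the mean-field regime the random phase approximation was justified for regular potentials in [BNPSS]. For the Coulomb potential, Christiansen, Hainzl and Nam proved the upper bound [CHN1] and the lower bound [CHN2], the latter also somewhat beyond mean-field scaling. In the thermodynamic limit there is an upper bound for regular potentials [BLPS], and Chen, Ma and Zhao [CMZ] recently proved the Gell-Mann–Brueckner formula through its constant term.

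For inhomogeneous densities, Lewin, Lieb and Seiringer [LLS] justified the first two terms of (1.1), and posed the derivation of the gradient terms as an open problem. To our knowledge $C_{\rm xc}$ has not been derived rigorously for the degenerate electron gas.

**Present work.** We prove (1.1) at high density, for the exact density functional and the unmodified Coulomb singularity. The gradient term lies below the Gell-Mann–Brueckner constant in our regime, so that we need a finer energy resolution than in the works above, and we need it without translation invariance. We obtain it by a probabilistic method which gives both bounds at once.

### 1.1 Main Result

We use units in which the Fermi momentum is of order one, so that the coupling constant $\alpha$ is proportional to the Wigner–Seitz radius $r_s$. Spin-$\frac12$ electrons move on $\Lambda=\mathbb R^3/\ell\mathbb Z^3$ and interact through
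$$
v(x)=\ell^{-3}\sum_{q\in(2\pi/\ell)\mathbb Z^3\setminus\{0\}}\frac{4\pi}{|q|^2}e^{iq\cdot x},\qquad D(\rho)=\frac12\iint v(x-y)\rho(x)\rho(y).
$$
The Mermin–Lieb functional [Me, Li] at temperature $T$ is
$$
\mathcal F[\rho]=\inf_{\rho_\Gamma=\rho}\Big\{\operatorname{Tr}\Big(-\frac12\sum_i\Delta_i+\alpha\sum_{i<j}v(x_i-x_j)\Big)\Gamma+T\operatorname{Tr}\Gamma\log\Gamma\Big\}.
$$
The infimum is over Fock space states which commute with the particle number $\mathcal N$. For a constant $\rho_0$, let $f(\rho_0)=\ell^{-3}\mathcal F[\rho_0]$ be the exact free energy density of the uniform gas on $\Lambda$.

**Assumption 1.1.** The density is $\rho(x)=n(x/\ell)$ for a fixed, strictly positive, real-analytic, $\mathbb Z^3$-periodic function $n$. Moreover
$$
\ell=\alpha^{-(1+\theta)/2},\qquad T=\alpha^{(1+\sigma)/2},\qquad 0<\theta\le\theta_0,\quad 0<\sigma\le\theta_0\theta .
$$

The inverse screening length and the plasma frequency are both of order $\sqrt\alpha$, and the assumption implies $\ell^{-1}\ll T\ll\sqrt\alpha\ll1$. Define
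$$
B=\frac\pi{288}+\frac1{48}\int_0^{\pi/2}\Big(2z+(6z+z^2)\cos^2t-\frac{z^3}3\Big)dt,\qquad z=\frac{\sin^2t}{1-t\cot t},\tag{1.2}
$$
and set $C_{\rm c}=(3\pi^2)^{2/3}B/(9\pi^4)$.

**Theorem 1.2 (Gradient expansion).** *There is an absolute constant $\theta_0>0$ such that, under Assumption 1.1 and as $\alpha\to0$,*
$$
\mathcal F[\rho]=\alpha D(\rho)+\int_\Lambda f(\rho)+\frac1{72}\int_\Lambda\frac{|\nabla\rho|^2}{\rho}+\alpha\,(C_{\rm x}+C_{\rm c})\int_\Lambda\frac{|\nabla\rho|^2}{\rho^{4/3}}+o(\alpha\ell).
$$

The last integral equals $\ell\int|\nabla n|^2n^{-4/3}$, so the error is of lower order. Let $\mathcal F_0$ and $f_0$ be the corresponding quantities without interaction, at the same $\ell$ and $T$.

**Corollary 1.3 (Exchange-correlation functional).** *Under the same assumption,*
$$
\mathcal F[\rho]-\mathcal F_0[\rho]-\alpha D(\rho)=\int_\Lambda(f-f_0)(\rho)+\alpha\,(C_{\rm x}+C_{\rm c})\int_\Lambda\frac{|\nabla\rho|^2}{\rho^{4/3}}+o(\alpha\ell).
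$$

We comment on the constant and on the regime.

**1.** Numerical quadrature gives $B\approx0.38792$. Hence $C_{\rm c}\approx0.004235$, which is the value of Ma and Brueckner, and $C_{\rm x}+C_{\rm c}\approx0.002568$. The theorem involves no infrared regularization and no separation of exchange from correlation. It confirms the sum of the two original values, and it excludes $\frac{10}7C_{\rm x}+C_{\rm c}$ in this regime.

**2.** On rescaling $\Lambda$ to a fixed torus, the coupling becomes a multiple of $k_F^{-b}$ with $b=(1-\theta)/(1+\theta)<1$. This is the scaling beyond mean field of [CHN2]. For the uniform gas, Theorems 2.1 and 3.1 give a two-sided version of their formula at positive temperature. The constant term of Gell-Mann and Brueckner has size $\alpha^2\ell^3$, which exceeds the gradient term by a factor $\alpha^{-\theta}$.

**3.** The condition $T\gg\ell^{-1}$ suppresses shell effects, which are not local in the density. We do not treat $T=0$, nor the limit $\ell\to\infty$ at fixed $\alpha$. The problem of [LLS] at fixed density therefore remains open.

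### 1.2 Outline of the Proof

#### Notation and the Reference System

Put $\kappa=\sqrt\alpha$, $\epsilon=\ell^{-1}$, $V=\ell^3$ and $\beta=T^{-1}$. We write $A\lesssim A'$, or $A=O^*(A')$, if $|A|\le C\kappa^{-C_0\theta}A'$. Here $C_0$ is an absolute constant, while $C$ may depend on $n,\theta,\sigma$. Thus $V\lesssim\kappa^{-3}$ and $\beta\lesssim\kappa^{-1}$.

Constants $c>0$ and $C$ in exponents of $\kappa$ are absolute. We fix a sufficiently small absolute $\eta>0$, and choose $\theta_0$ last. A term is *negligible* if it is $o(\alpha\ell)=o(\kappa^{1-\theta})$. Terms of size $O(\kappa^\infty)$ are dropped without comment.

A potential $U(x)=\tilde U(\epsilon x)$ is *admissible* if $\tilde U$ lies in a fixed bounded set of periodic holomorphic functions on a strip, and is real and bounded below by a fixed positive number on $\mathbb R^3$. All estimates are uniform in admissible $U$. Set
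$$
k=\sqrt{2U},\qquad h=-\tfrac12\Delta-U,\qquad\gamma=(1+e^{\beta h})^{-1},\qquad w=\alpha k/\pi,
$$
$$
\mathbb H=d\Gamma(h+w)+\alpha\Big(\sum_{i<j}v(x_i-x_j)-d\Gamma(v*\rho_\gamma)+D(\rho_\gamma)\Big).
$$
The term $w$ compensates for the local exchange potential. We write $\Omega(\mathbb H)=-T\log\operatorname{Tr}e^{-\beta\mathbb H}$ and $\Omega_0=\Omega(d\Gamma(h))$. Integral kernels refer to one spin component, while one-body traces include spin. Schatten norms are denoted by $\|\cdot\|_p$.

For a number $E\in[\kappa^{-3\theta},2\kappa^{-3\theta}]$, to be chosen in Section 3, let
$$
P=1(h\le E),\qquad Q=1-P,\qquad P_0=1(h\le1),\qquad P_1=P-P_0 .
$$
With $e_q=e^{iq\cdot x}$, Appendix A.2 gives
$$
1(|h|\le s)(x,x)\le Cs\quad(T\le s\le1),\qquad 1(h\le s)(x,x)\le Cs^{3/2}\quad(s\ge1),\tag{1.3}
$$
$$
\|Qe_qP_0\|=O(\kappa^\infty)\quad(|q|\le2),\qquad \operatorname{Tr}\gamma e_{-q}(1-\gamma)e_q\lesssim|q|V\quad(q\ne0).\tag{1.4}
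$$

#### Extraction of the Correlation Energy

The Hubbard–Stratonovich transformation writes the partition function as the mean of a random determinant; see [FKSS] for a rigorous use of this representation for bosons. The determinant is complex, and typically exponentially small. We show that its phase is nevertheless small outside a very unlikely event. That event is controlled by a second moment, which is the partition function of two oppositely charged species. In the latter the long waves can be discarded by positivity, and the short waves are handled by Gaussian isoperimetry. The result is the ring sum together with second-order exchange, as in [CHN2].

#### Expansion in Gradients

Momentum transfers of order one contribute only local terms beyond first order in $\alpha$. The gradient term comes from the exchange energy and from the ring sum at transfers of order $\kappa$. We expand these by means of the Hadamard parametrix and the Weyl calculus. Formal gradient expansions of the ring sum go back to Langreth and Perdew [LP], and a semiclassical treatment for atoms is due to Kunz and Rueedi [KR].

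#### Concluding Theorem 1.2

The lower bound follows by duality. For the upper bound we mix the Gibbs state with a small amount of a quasi-free state, chosen so that the density is exactly $\rho$.

**Organization of the paper.** Section 2 computes the free energy with an energy cutoff, and Section 3 removes the cutoff. Section 4 contains the gradient expansion, and Section 5 completes the proof. The one-body estimates are in the appendix.

## 2 Extraction of the Correlation Energy by Gaussian Integration

In this section we study the compression $\mathbb H_P$ of $\mathbb H$ to the Fock space over $\operatorname{Ran}P$. Write $\alpha v(x-y)=\sum_jf_j(x)f_j(y)$. The $f_j$ are $(2\alpha\hat v(q_j)/V)^{1/2}$ times $\cos(q_j\cdot x)$ or $\sin(q_j\cdot x)$, with one cosine and one sine for each pair $\pm q$. With $A_j=Pf_jP$ and $\mathbb A_j=d\Gamma(A_j)-\operatorname{Tr}\gamma A_j$,
$$
\mathbb H_P=d\Gamma(h+u)+\frac12\sum_j\mathbb A_j^2,\qquad u=PwP-\frac12\sum_jA_j^2 .\tag{2.1}
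$$
Since $\|Pe_qP\|\le C_N(\sqrt E/|q|)^N$, we may discard the modes $|q_j|>\kappa^{-1}$. Also $\sum_j\|A_j\|^2\lesssim\alpha$, and the modes $|q_j|\le s$ contribute at most $C\alpha s$ to this sum.

Let $G_+(\tau)=e^{-\tau h}(1-\gamma)$ and $G_-(\tau)=e^{\tau h}\gamma$. For $\omega\in2\pi T\mathbb Z$ define the response operator on $L^2(\Lambda)$ by
$$
\chi_\omega(x,y)=2\int_0^\beta\cos(\omega\tau)\,G_+(\tau;x,y)G_-(\tau;x,y)\,d\tau .
$$
Let $\chi^P_\omega$ be defined in the same way from $PG_\pm$. The exchange, ring and second-order exchange energies are
$$
E_{\rm x}[v]=-\alpha\iint v(x-y)\gamma(x,y)^2,\qquad
E_{\rm ring}[v]=\frac T2\sum_\omega\operatorname{Tr}\big(\log(1+\alpha v\chi^P_\omega)-\alpha v\chi^P_\omega\big),
$$
$$
E_{\rm ex}=\frac14\int_0^\beta\sum_{i,j}\operatorname{Tr}\big(A_iG_+(\tau)A_jG_-(\tau)\big)^2\,d\tau .
$$

**Theorem 2.1.** *We have $E_{\rm ring}[v],E_{\rm ex}=O^*(\kappa)$ and*
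$$
\Omega(\mathbb H_P)=\Omega_0+\int w\rho_\gamma+E_{\rm x}[v]+E_{\rm ring}[v]+E_{\rm ex}+O(\kappa^{1+c}).
$$
*The density $\rho'$ of the Gibbs state of $\mathbb H_P$ obeys $\|\rho'-\rho_\gamma\|_{L^2}\le C\kappa^{1/2+c}$.*

We use the following standard facts about a standard Gaussian vector $g$ [Le, Ja, LuP].

- *Poincaré inequality:* $\operatorname{Var}F\le\mathbb E|\nabla F|^2$.
- *Isoperimetry:* if $\mathbb P(\mathcal G)\ge\frac12$, then $\mathbb P(\operatorname{dist}(g,\mathcal G)>r)\le e^{-r^2/2}$.
- *Hypercontractivity:* a polynomial $F$ of degree at most $d$ has comparable $L^p$ norms, and $\mathbb P(|F|>t\|F\|_{L^2})\le C_de^{-c_dt^{2/d}}$.
- *Noncommutative Khintchine inequality:* for $p\ge2$, $\mathbb E\|\sum g_aK_a\|_p^p\le C_p\operatorname{Tr}\big((\sum K_aK_a^*)^{p/2}+(\sum K_a^*K_a)^{p/2}\big)$.

### 2.1 The Random Determinant

Let $\mathsf G=(\partial_\tau+h)^{-1}$ act on antiperiodic functions on $[0,\beta]$ with values in $\operatorname{Ran}P$. This operator is normal. We fix a normal square root and put $K(b)=\mathsf G^{1/2}b\,\mathsf G^{1/2}$.

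Divide $[0,\beta]$ into intervals $I_l$ of equal length $\delta$, where $\delta$ is comparable to a sufficiently high fixed power of $\kappa$. For $a=(j,l)$ let
$$
K_a=K(\delta^{-1/2}1_{I_l}A_j),\qquad K_g=\sum_ag_aK_a,\qquad K_u=K(u),\qquad K=K_u+iK_g .
$$
Traces of products of $K_u$ and the $K_a$ are real. Define
$$
Z(g)={\det}_2(1+K),\qquad\Pi_{ab}=-\operatorname{Tr}K_aK_b,\qquad\mathsf C=\sum_aK_a^2 .
$$

**Proposition 2.2.** *We have $e^{-\beta\Omega(\mathbb H_P)}=(1+O(\kappa))\,e^{-\beta(\Omega_0+\operatorname{Tr}\gamma u)}\,\mathbb EZ$.*

**Proof:** Let $b_l=u+i\delta^{-1/2}\sum_jg_{jl}A_j$. The time-ordered product satisfies
$$
\operatorname{Tr}\prod_le^{-\delta(d\Gamma(h+b_l)-\operatorname{Tr}\gamma b_l)}=e^{-\beta\Omega_0}Z(g).
$$
Indeed, on replacing $b$ by $tb$, both sides are entire in $t$, agree at $t=0$ and have the same logarithmic derivative.

The mean of one factor is self-adjoint, by the symmetry $g\to-g$. By Taylor expansion it equals $1-\delta(\mathbb H_P-\operatorname{Tr}\gamma u)+O(\delta^2\kappa^{-C})$ in norm. It is therefore $\exp(-\delta(\mathbb H_P-\operatorname{Tr}\gamma u+O(\delta\kappa^{-C})))$, and the claim follows by independence. ∎

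The kernel of $\mathsf G$ is $G_+(\tau-\tau')$ for $\tau>\tau'$ and $-G_-(\tau'-\tau)$ for $\tau<\tau'$. It is bounded, and Lipschitz off the diagonal. The traces that we use are thus Riemann sums, and they may be replaced by their limits as $\delta\to0$ with errors $O(\delta^{1/2}\kappa^{-C})$. In this sense
$$
\tfrac T2\operatorname{Tr}\Pi=\tfrac12\sum_j\operatorname{Tr}\gamma A_j(1-\gamma)A_j,\qquad\tfrac T2\operatorname{Tr}(\log(1+\Pi)-\Pi)=E_{\rm ring}[v],\tag{2.2}
$$
$$
\tfrac T4\sum_{a,b}\operatorname{Tr}K_aK_bK_aK_b=E_{\rm ex},\qquad K_u+\mathsf C=K(\Sigma),\qquad\Sigma:=PwP-\sum_jA_j\gamma A_j .\tag{2.3}
$$
The identity for $K_u+\mathsf C$ is meant inside a trace with one further factor. It holds because the two one-sided values of $\mathsf G$ on the diagonal average to $\frac12-\gamma$.

Let $\lambda_i$ and $\gamma_i$ be the eigenvalues of $h$ and $\gamma$. For real symmetric $b(\tau)$ with normalized Fourier coefficients $\hat b(\omega)$,
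$$
-\operatorname{Tr}K(b)^2=\sum_{\omega,i,j}\frac{(\gamma_i-\gamma_j)(\lambda_j-\lambda_i)}{(\lambda_j-\lambda_i)^2+\omega^2}\,|\hat b_{ij}(\omega)|^2\ge0 ,\tag{2.4}
$$
where terms with $\omega=0$ and $\lambda_i=\lambda_j$ are understood as limits. In particular $\Pi\ge0$.

**Proposition 2.3.** *The following bounds hold.*

*(i) For a scalar field $\varphi$, $\|K(P\varphi P)\|_2^2\lesssim\int_0^\beta\int_\Lambda|\varphi|^2$. Hence $\|K_g\|_2^2\lesssim\alpha s^{-2}|g|^2$ if only modes $|q_j|\ge s$ occur, and $\|K_g\|_2\lesssim|g|$ always.*

*(ii) $\sum K_aK_a^*$ and $\sum K_a^*K_a$ are $\lesssim\alpha|\mathsf G|$, with an additional factor $s$ if only modes $|q_j|\le s$ occur. Moreover*
$$
\mathbb E\|K_g\|_4^4\lesssim1,\qquad\mathbb E\|K_g\|_6^6\lesssim\kappa,\qquad\|K_u\|_2\lesssim1,\qquad\|K_u\|_4\lesssim\kappa^{1/2}.
$$

*(iii) $\|\Pi\|_2\lesssim1$, and the modes $|q_j|\le s$ contribute $O^*(s^2/\alpha)$ to $\operatorname{Tr}\Pi$.*

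**Proof:** By (1.3), the kernel of $|\mathsf G|^2$ is $O^*(1)$ on the diagonal, and $\operatorname{Tr}|\mathsf G|^p\lesssim V\beta^{p-1}$ for $p\ge2$. Part (i) follows from $\operatorname{Tr}\bar\varphi|\mathsf G|\varphi|\mathsf G|\le\operatorname{Tr}|\varphi|^2|\mathsf G|^2$.

For (ii), use $|\mathsf G|\le|\partial_\tau|^{-1}$ and $\|1_{I_l}|\partial_\tau|^{-1}1_{I_l}\|\le C\delta\log(\beta/\delta)$. These give the first assertion. The Khintchine inequality then yields $\mathbb E\|K_g\|_{2p}^{2p}\lesssim\alpha^pV\beta^{p-1}\lesssim\kappa^{p-2}$ for $p=2,3$. Also $\|K_u\|_p\le\|u\|\|\mathsf G\|_p$.

For (iii), the statement about the trace follows from (2.2) and (1.4). The diagonal block of $\Pi$ belonging to a dyadic shell $|q_j|\sim s$ has norm $O^*(\alpha/s^2)$ by (i). Its Hilbert–Schmidt norm is therefore $O^*(1)$. Since $\Pi\ge0$, $\|\Pi\|_2$ is at most the sum of these norms, and there are logarithmically many shells. ∎

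### 2.2 An A Priori Bound

Suppose that $\|K\|\le\frac12$ and that $K'$ is Hilbert–Schmidt. Put $Y=(1+K)^{-1}K'$. The identity ${\det}_2((1+K)(1+Y))={\det}_2(1+K){\det}_2(1+Y)e^{-\operatorname{Tr}KY}$ and the bound $|{\det}_2(1+Y)|\le e^{\|Y\|_2^2/2}$ [Si] give
$$
\log|{\det}_2(1+K+K')|\le\log|{\det}_2(1+K)|-\operatorname{Re}\operatorname{Tr}KY+2\|K'\|_2^2 .\tag{2.5}
$$

**Proposition 2.4.** *We have $\mathbb E|Z|^2\le\exp(-\operatorname{Tr}\Pi+O^*(1))$. This remains true after any of the following changes: multiplying the $\mathbb A_j$ in (2.1) by numbers in $[0,1]$, replacing $h$ by $h-\frac12P_1$, or adding $Pw_1P$ to $u$ with $\|K(Pw_1P)\|_2\le\frac14$.*

**Proof:** We have $\overline{Z(g)}=Z(-g)$. By the proof of Proposition 2.2, $\mathbb E|Z|^2$ is therefore, up to a factor $1+O(\kappa)$, a normalized partition function on the doubled Fock space. Its interaction is
$$
\tfrac12\sum_j(\mathbb A_j\otimes1-1\otimes\mathbb A_j)^2 .
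$$
Deleting some of the squares increases this partition function. We delete those with $|q_j|\le\kappa^{1-C\theta}$, where $C$ is so large that afterwards $\|K_\xi\|_2\le|\xi|/10$ for all $\xi$. This changes $\operatorname{Tr}\Pi$ by $O^*(1)$.

By Proposition 2.3 and Chebyshev's inequality, there is an event $\mathcal G_0$ of probability at least $\frac12$ on which
$$
\|K\|\le\tfrac12,\qquad\|K\|_4+|\Pi g|+|\langle g,\Pi g\rangle-\operatorname{Tr}\Pi|\lesssim1 .
$$
There $\log Z=-\frac12\operatorname{Tr}K^2+\frac13\operatorname{Tr}K^3+O(\|K\|_4^4)$. The terms $i\operatorname{Tr}K_uK_g$ and $i\operatorname{Tr}K_g^3$ are imaginary, and the other terms containing $K_u$ are $O^*(1)$ by Hölder's inequality. Hence $\log|Z|=-\frac12\operatorname{Tr}\Pi+O^*(1)$ on $\mathcal G_0$.

Now apply (2.5) with $K'=iK_\xi$. Then
$$
|\operatorname{Tr}KY|\le|\langle\Pi g,\xi\rangle|+(\|K_u\|_2+2\|K\|_4^2)\|K_\xi\|_2\lesssim|\xi| .
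$$
So for every $g$, with $r=\operatorname{dist}(g,\mathcal G_0)$,
$$
\log|Z(g)|\le-\tfrac12\operatorname{Tr}\Pi+O^*(1+r)+r^2/50 .
$$
The claim follows by isoperimetry. The listed changes preserve all the estimates that we used. ∎

### 2.3 Proof of Theorem 2.1

If $\|K\|\le\frac12$, then
$$
\log Z=-\tfrac12\operatorname{Tr}K^2+\tfrac13\operatorname{Tr}K^3-\tfrac14\operatorname{Tr}K^4+O(\|K\|\|K\|_4^4).
$$
We simplify the polynomial on the right, up to errors $O^*(\kappa^{1/2})$ in $L^2(\mathbb P)$.

The cubic terms with at least two factors $K_u$, and the quartic terms with at least one, are such errors by Hölder's inequality.

By Proposition 2.3(i), $\sum_a|\operatorname{Tr}K_aY|^2\lesssim\|Y\|_2^2$ for every $Y$. The Poincaré inequality therefore gives
$$
\operatorname{Var}\operatorname{Tr}K_g^4\lesssim\mathbb E\|K_g\|_6^6\lesssim\kappa,\qquad\operatorname{Var}\operatorname{Tr}K_uK_g^2\lesssim\|K_u\|_4^2\,\mathbb E\|K_g\|_4^2\lesssim\kappa .
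$$
The two means are $2\operatorname{Tr}\mathsf C^2+4\beta E_{\rm ex}$ and $\operatorname{Tr}K_u\mathsf C$.

Finally, $\operatorname{Tr}K_g^3-3\operatorname{Tr}\mathsf CK_g$ has mean zero and variance at most $6\sum_{a,b,d}|\operatorname{Tr}K_aK_bK_d|^2$. By Proposition 2.3(ii), $\sum_{b,d}\|K_bK_d\|_2^2\lesssim1$. This improves to $O^*(\kappa)$ if both $b$ and $d$ have momenta at most $\kappa^{1/2}$. If instead one of the three indices has a larger momentum, we sum over it first and gain the factor $\alpha/\kappa=\kappa$ from (i). So this variance is also $O^*(\kappa)$.

By (2.3), the polynomial has become
$$
-\tfrac12\langle g,\Pi g\rangle-\beta E_{\rm ex}-i\operatorname{Tr}K(\Sigma)K_g-\tfrac12\operatorname{Tr}K(\Sigma)^2 .
$$
Proposition A.4 states that $|\operatorname{Tr}K(\Sigma)^2|\lesssim\kappa^{2\eta}$. By the Cauchy–Schwarz inequality for the form (2.4), the term linear in $g$ is then $O^*(\kappa^\eta)$ in $L^2(\mathbb P)$.

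Apply hypercontractivity to the sum of the errors, to $\|K_g\|_4^4$ and to $\|K_g\|_6^6$. We obtain an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le Ce^{-\kappa^{-c}}$ on which $\|K\|\le\kappa^{1/12}$, $\|K\|_4\le\kappa^{-1/100}$ and
$$
Z=e^{-\frac12\langle g,\Pi g\rangle-\beta E_{\rm ex}}\,(1+O(\kappa^c)).
$$

We have $\beta E_{\rm ex}\lesssim1$ by Proposition 2.3(ii), and $\mathbb Ee^{-\frac12\langle g,\Pi g\rangle}\ge e^{-\frac12\operatorname{Tr}\Pi}$. On the other hand, $\mathbb E|Z|^2$ and $\mathbb Ee^{-\langle g,\Pi g\rangle}$ are at most $e^{-\operatorname{Tr}\Pi+O^*(1)}$. By the Cauchy–Schwarz inequality, the relative contribution of $\mathcal G^c$ is at most $\exp(O^*(1)-\kappa^{-c}/2)$. This is $O(\kappa^\infty)$ if $\theta_0$ is small. Therefore
$$
\mathbb EZ=e^{-\beta E_{\rm ex}}\det(1+\Pi)^{-1/2}(1+O(\kappa^c)).
$$
The formula for $\Omega(\mathbb H_P)$ follows from Proposition 2.2 and (2.2). Also $|E_{\rm ring}[v]|\le T\|\Pi\|_2^2\lesssim\kappa$.

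To estimate the density, add a real potential $w_1$ with $\|w_1\|_{L^2}\le\kappa^{1/2+c'}$, where $c'>0$ is absolute. Apply (2.5) with $K'=K(Pw_1P)$, so that $\|K'\|_2^2\lesssim\beta\|w_1\|_{L^2}^2$. On $\mathcal G$,
$$
\operatorname{Re}\operatorname{Tr}KY=\operatorname{Tr}K_uK'+\operatorname{Tr}K_g^2K'+O(\kappa^c).
$$
This polynomial has mean $\operatorname{Tr}K(\Sigma)K'=O^*(\kappa^\eta)$ and variance $\lesssim\mathbb E\|K_g\|^2\lesssim\kappa^{1/3}$. After shrinking $\mathcal G$, the modulus of the determinant thus grows at most by the factor $\exp(C\kappa^c+2\|K'\|_2^2)$ on $\mathcal G$, with $c$ independent of $c'$. The complement is controlled as before. By concavity,
$$
\int w_1\rho'\ge\Omega(\mathbb H_P+d\Gamma(Pw_1P))-\Omega(\mathbb H_P)\ge\int w_1\rho_\gamma-CT\kappa^c-O^*(\|w_1\|_{L^2}^2).
$$
Take $c'=c/2$, and let $w_1$ be a multiple of $\rho_\gamma-\rho'$ of maximal allowed norm. This proves the last assertion. ∎

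## 3 Removal of the Energy Cutoff

In this section we compare $\mathbb H_P$ with the full Coulomb Hamiltonian.

**Theorem 3.1.** *The cutoff $E$ can be chosen so that $\Omega(\mathbb H_P)-C\kappa\le\Omega(\mathbb H)\le\Omega(\mathbb H_P)$.*

The upper bound is the variational principle, so we turn to the lower bound.

#### Choice of the Cutoff

Let $M=\kappa^{9/10}$ and let $\varphi_i$ be the eigenfunctions of $h$. Integrating over the allowed values of $E$ gives, for $|q|\le1$,
$$
\int\|Qe_qP\|_2^2\,dE\le\sum_{\lambda_i\le2\kappa^{-3\theta}}\sum_j|\langle\varphi_j,e_q\varphi_i\rangle|^2|\lambda_j-\lambda_i|\le\sum_{\lambda_i\le2\kappa^{-3\theta}}\|[h,e_q]\varphi_i\|\lesssim|q|V .
$$
We can therefore fix $E$ such that
$$
\mathfrak b:=\frac\alpha V\sum_{|q|\le2M}\hat v(q)\|Qe_qP\|_2^2\lesssim\alpha M^2V\lesssim\kappa^{4/5}.\tag{3.1}
$$
Let $\mathcal N_Q=d\Gamma(Q)$, $\mathcal N_1=d\Gamma(P_1)$ and $\mathbb S=\frac12\sum_{|q_j|\le2M}\mathbb A_j^2$.

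**Proposition 3.2.** *For each fixed $C_1$, on the subspace $\mathcal N\le C_1V$,*
$$
\mathbb H\ge\mathbb H_P-\kappa^{1/3}(\mathcal N_1+\mathbb S)+\tfrac12d\Gamma(QhQ)-C\kappa .
$$

**Proof:** Decompose the two-body operator $v$ with respect to $P\otimes P$ and its complement. On the complement we use $v\ge-C/\ell$, which costs at most $C\alpha\ell^{-1}\mathcal N\mathcal N_Q\le C\alpha\ell^2\mathcal N_Q$. The one-body potentials cost the same on $\operatorname{Ran}Q$. Note that $\alpha\ell^2\ll E$.

The off-diagonal part is $\mathbb Y+\mathbb Y^*$, where (with spin sums understood)
$$
\mathbb Y=\int\psi_Q^*(x)\,\Xi_x\,\psi_P(x)\,dx,\qquad\Xi_x=\alpha\,d\Gamma\big((P+\tfrac12Q)v_xP\big)-\alpha v*\rho_\gamma(x)+w(x).
$$
Here $v_x=v(\cdot-x)$, and $\psi_P$ is the field operator projected to $\operatorname{Ran}P$. Split $\hat v$ smoothly into low, middle and high parts, supported in $|q|\le2M$, $M\le|q|\le2$ and $|q|\ge1$. We assign $w$ to the high part. Let $\Psi$ be a unit vector.

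*Middle and high parts.* The Birman–Solomyak inequality [Si] bounds $\|\varphi(1-\Delta)^{-2}\|_1$ by $C$ times the sum of the $L^2$ norms of $\varphi$ on unit cubes. It gives
$$
\|v^{\rm mid}_xP\|_1\lesssim M^{-2},\qquad\|v_x^{\rm high}P\|_1\lesssim1,\qquad\|v_x^{\rm high}P_0\|_1\le C .
$$
Thus these parts of $\Xi_x$ have norm $O^*(\kappa^{1/5})$. Write $\psi_P=\psi_{P_0}+\psi_{P_1}$. The terms with $\psi_{P_1}$ contribute at most $O^*(\kappa^{1/5})\|\mathcal N_Q^{1/2}\Psi\|\|\mathcal N_1^{1/2}\Psi\|$. The middle term with $\psi_{P_0}$ is $O(\kappa^\infty)$ by (1.4).

For the high term with $\psi_{P_0}$, use $\|\psi_{P_0}(x)\|\le C$ and $\|d\Gamma(bP_1)\Psi\|\le\|b\|_1\|\mathcal N_1^{1/2}\Psi\|$. This bounds it by
$$
\alpha V^{1/2}\|\mathcal N_Q^{1/2}\Psi\|\big(C+O^*(1)\|\mathcal N_1^{1/2}\Psi\|\big).
$$

*Low part.* Let $\mathbb B_q^*=d\Gamma(Qe_qP)$ and $\mathbb A(q)=d\Gamma(Pe_qP)-\operatorname{Tr}\gamma e_q$. This part of $\mathbb Y$ is
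$$
\frac\alpha V\sum_q\hat v^{\rm low}(q)\Big(\mathbb B_q^*\big(\mathbb A(-q)+\tfrac12\mathbb B_{-q}^*\big)-d\Gamma(Qe_qPe_{-q}P)\Big).
$$
If $b=QbP$, the canonical anticommutation relations give $\|d\Gamma(b)^*\Psi\|\le\|b\|_2\|\mathcal N_Q^{1/2}\Psi\|$ and $\|d\Gamma(b)\Psi\|\le\|b\|_2\|(\mathcal N_Q+1)^{1/2}\Psi\|$. The expectation of the low part is hence at most
$$
C\|\mathcal N_Q^{1/2}\Psi\|\Big(\mathfrak b^{1/2}\|\mathbb S^{1/2}\Psi\|+\mathfrak b\|(\mathcal N_Q+1)^{1/2}\Psi\|+(\alpha M\mathfrak b)^{1/2}\Big).
$$
Together with (3.1), these bounds yield
$$
\pm(\mathbb Y+\mathbb Y^*)\le\tfrac E4\mathcal N_Q+\kappa^{1/3}(\mathcal N_1+\mathbb S)+C\alpha^2V/E+\kappa^{3/2}.
$$
Since $\alpha^2V/E\le\kappa$, the claim follows. ∎

**Proof of Theorem 3.1:** For $\mathcal N\ge V$, Onsager's argument bounds the Coulomb part of $\mathbb H$ below by $-C\alpha\mathcal N(\mathcal N/V)^{1/3}$. (Subtract the non-negative periodic Yukawa potential of mass $(\mathcal N/V)^{1/3}$ and complete the square.) The kinetic energy is at least $c\mathcal N(\mathcal N/V)^{2/3}$. If $C_1$ is large, the sectors $\mathcal N>C_1V$ therefore carry an exponentially small fraction of the partition function. On the other sectors we apply Proposition 3.2. The trace over the $Q$ modes is $1+O(\kappa^\infty)$.

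It remains to estimate the concave function $\phi(t)=\Omega(\mathbb H_P-t(\mathcal N_1+\mathbb S))$. Propositions 2.2 and 2.4 and (2.2) show that $\phi(\frac12)$ is at least its first-order approximation minus $O^*(\kappa)$. By the variational principle, $\phi(0)$ is at most its own first-order approximation. By (1.4), the two approximations differ by $O^*(\alpha M^2V)=O^*(\kappa^{4/5})$. Concavity now gives $\phi(\kappa^{1/3})\ge\phi(0)-O^*(\kappa^{17/15})$. ∎

## 4 Expansion of the Exchange and Correlation Terms

In this section we expand the three energies of Theorem 2.1. We call an expression *local* if it has the form $\int_\Lambda\mathsf e(U(x))\,dx$, where $\mathsf e$ may depend on $\alpha,\theta,\sigma$ and on the admissible class, but not on the particular potential.

**Theorem 4.1.** *There is such a function $\mathsf e$, with $\mathsf e'(U)=-\alpha k^2/\pi^3+o(\alpha)$, for which*
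$$
E_{\rm x}[v]+E_{\rm ring}[v]+E_{\rm ex}=\int_\Lambda\mathsf e(U)+\frac{\alpha}{\pi^4}\Big(B-\frac\pi{144}\Big)\int_\Lambda|\nabla k|^2+o(\alpha\ell).
$$

Throughout, $X$ is the midpoint of $x$ and $y$, $r=|x-y|$, and $\hat r$ is the direction of $x-y$. The superscript "loc" denotes the kernel on $\mathbb R^3$ for the constant potential $U(X)$. We fix a radial cutoff $0\le\zeta\le1$, supported in the unit ball and equal to one on the ball of radius $\frac12$. We also fix $q_0\le1$ with $2q_0\le\min k$ for all admissible potentials.

### 4.1 The Longest Waves

Let $m=\kappa^{1+3\theta/4}$, so that $\epsilon\ll m\ll T$, and put
$$
\hat v_m(q)=\frac{4\pi}{q^2+m^2\zeta(q/m)},\qquad\hat v_1=\hat v_m\,\zeta(q/q_0)^2,\qquad v_2=v_m-v_1 .
$$

**Proposition 4.2.** *Replacing $v$ by $v_m$ changes $E_{\rm x}+E_{\rm ring}$ by a constant of size $O(\alpha m)$ times $\int\rho_\gamma$, up to a negligible error.*

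**Proof:** With $d=v-v_m$ we have $E_{\rm x}[d]+\frac\alpha2d(0)\int\rho_\gamma=\frac T2\sum_\omega\operatorname{Tr}\alpha d\chi_\omega^P$ and $d(0)=O(m)$. It remains to bound the change of $\frac T2\sum_\omega\log\det(1+\alpha v\chi^P_\omega)$.

For $\omega\ne0$, (2.4) and the $f$-sum rule give
$$
0\le\chi^P_\omega\le\chi_\omega\le C\omega^{-2}(-\Delta).\tag{4.1}
$$
So the change of the logarithm is at most $\alpha\operatorname{Tr}|d|\chi_\omega\le C\alpha m^3V/\omega^2$, where $|d|$ is the modulus of the convolution operator. For $\omega=0$ the perturbation has rank $O(m^3V)$, and the change is $O(m^3V|\log\kappa|)$. The total is $O(m^3V(\alpha\beta+T|\log\kappa|))$, which is negligible. ∎

By (A.4), $\int\rho_\gamma$ is local up to $O(\epsilon^2V)$, so this change is local up to a negligible error.

### 4.2 The Short Waves

**Proposition 4.3.** *Up to a negligible error, $E_{\rm ring}[v_m]-E_{\rm ring}[v_1]+E_{\rm ex}$ is local, with a density whose derivative is $o(\alpha)$.*

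**Proof:** The function $\log(1+x)-x+x^2/2$ has derivative between $0$ and $x^2$ for $x\ge0$. Also $\|\alpha v_2\|\|\chi_\omega^P\|\lesssim\alpha$. As in Proposition 2.3(iii), the squared Hilbert–Schmidt norms of $\alpha v_m^{1/2}\chi^P_\omega v_m^{1/2}$ sum to $O^*(1)$. Hence
$$
E_{\rm ring}[v_m]-E_{\rm ring}[v_1]=-\frac{\alpha^2T}4\sum_\omega\operatorname{Tr}v_2\chi^P_\omega(2v_1+v_2)\chi^P_\omega+O^*(T\alpha).
$$

In this expression and in $E_{\rm ex}$, multiply the Fourier transform of each potential by $1-\zeta(q/\kappa^\eta)$. This costs $O^*(\kappa^\eta\alpha^2V)$. For the direct term this follows from (1.4). For $E_{\rm ex}$ it follows from Hölder's inequality and the bound $\|PG_\pm(\tau)\|_4^4\lesssim V/(1+\tau)$ for $\tau\le\beta/2$. The new potentials $v',v''$ decay rapidly beyond $r=\kappa^{-\eta}$. Their $L^1$ norms are $O(\kappa^{-2\eta})$ and their squared $L^2$ norms are $O(\kappa^{-\eta})$.

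By the symmetry $\tau\to\beta-\tau$, both terms are now constant multiples of
$$
\alpha^2\int_0^{\beta/2}\operatorname{Tr}\big(v'\,(PG_+)^{\otimes2}\,v''\,G_-^{\otimes2}\big)\,d\tau,
$$
with the transposition of the two particles inserted in the case of $E_{\rm ex}$. In this range of $\tau$ we may replace $G_-$ by $P_0G_-$.

By (1.4) and (1.3), $\|(1-P^{\otimes2})v'P_0^{\otimes2}\|_2^2\le CV$, and likewise for $v''$. On the complement of $P^{\otimes2}$ we have $G_+^{\otimes2}\le Ce^{-\tau E}$. Omitting $P$ therefore costs $C\alpha^2V/E\le C\kappa$.

The trace is $O(\kappa^{-\eta}V)$, so we can omit $\tau\le\kappa^{3\eta}$. In position space, the Cauchy–Schwarz inequality bounds the trace by
$$
C\|v'\|_{L^1}\|v''\|_{L^1}\|G_+\|_2^2\,\sup_{x,y}|G_-(x,y)|^2 .
$$
For $\tau\ge1$ this is $O(\kappa^{-4\eta}V\tau^{-3})$ by (1.3), so we can omit $\tau\ge\kappa^{-3\eta}$. By the same bound and (A.3), we can omit the region where the arguments of a factor $G_+$ are more than $\kappa^{-30\eta}$ apart. We can also restrict the potentials to $r\le\kappa^{-2\eta}$. All these omissions cost $O(\kappa^\eta\alpha^2V)$.

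In the remaining integral all four points lie within distance $C\kappa^{-30\eta}$ of each other. By (A.3), each propagator can be replaced by the homogeneous one for the value of $U$ at the first point. The total error is $O(\epsilon\kappa^{-C\eta}\alpha^2V)$. The result is local, and its density has derivative $O(\alpha^2\kappa^{-C\eta})$. ∎

### 4.3 The Exchange Term

Split $v_m=v_{\rm near}+v_{\rm far}$, with $v_{\rm near}=\zeta(\kappa^\eta x)v_m$. Let $\chi^{(2)}_\omega$ be the kernel (A.5). We write $\bar\chi_2(X,q,\omega)$ for the angular average of its Fourier transform, and abbreviate
$$
\langle\!\langle F\rangle\!\rangle=\frac T2\sum_\omega\int_\Lambda dX\int\frac{dq}{(2\pi)^3}\,F .
$$

**Proposition 4.4.** *Up to a negligible error,*
$$
E_{\rm x}[v_m]=-\alpha\int_\Lambda dX\int_{\mathbb R^3}v_m(\gamma^{\rm loc})^2-\frac\alpha{144\pi^3}\int_\Lambda|\nabla k|^2+\langle\!\langle\alpha\hat v_{\rm far}\bar\chi_2\rangle\!\rangle .
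$$
*The density of the first term has derivative $-\alpha k^2/\pi^3+o(\alpha)$.*

**Proof:** In the near part we use (A.4). The correction to the local term is $-2\alpha\iint v_{\rm near}\,g\,\mathcal Dg$ with $g=\gamma^{\rm loc}$. In it we may set $T=0$ and $v_m=1/r$, at the cost of $O(\alpha\ell\,T\kappa^{-C\eta})$. Then
$$
g=\frac{\sin kr-kr\cos kr}{2\pi^2r^3},\qquad g'=\frac{\sin kr}{2\pi^2r},
$$
where primes denote $\partial_U$. Averaging over $\hat r$ and integrating by parts in $X$ turns the correction into
$$
\alpha\int_\Lambda|\nabla U|^2\int_{\mathbb R^3}\frac{\zeta(\kappa^\eta x)}r\Big(\frac{r^2}{72}(g^2)''+\frac1{24}(g^2)'''-\frac1{24}(g'^2)'\Big).
$$
Against the weight $\zeta(\kappa^\eta x)/r$, the functions $g^2$, $r^2g^2$ and $g'^2$ have the integrals
$$
\frac{k^4}{4\pi^3},\qquad\frac{k^2}{2\pi^3}(\log k+c_1),\qquad\frac1{2\pi^3}(\log k+c_2).
$$
Here $c_1,c_2$ do not depend on $k$, and the errors tend to zero together with their derivatives in $k$. The inner integral thus tends to $(2\pi^3k^2)^{-1}(\frac1{36}-\frac1{24})$. Since $|\nabla U|=k|\nabla k|$, this gives the second term.

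In the far part we use the resolvents $R_\nu$ of Appendix A.1 and write
$$
\gamma^2=2T^2\operatorname{Re}\sum_{\nu,\nu'>0}\big(R_\nu R_{\nu'}+R_\nu\overline{R_{\nu'}}\big).
$$
Terms with $\nu+\nu'>1$ are exponentially small for $r\ge\kappa^{-\eta}/2$. The terms $R_\nu R_{\nu'}$ have a non-stationary phase in $r$ and contribute $O(\kappa^\infty)$. The same holds for their local versions. To the other terms we apply (A.6). This gives the last term of the claim, with an error $O(\alpha\ell(\kappa^\eta+\epsilon^2\beta^2))$.

The statement about the derivative follows by dominated convergence, since $|\gamma^{\rm loc}\partial_U\gamma^{\rm loc}|\le C(1+r)^{-3}$. ∎

### 4.4 The Ring Term

Let $\chi_0(U(X),q,\omega)$ be the Lindhard function, that is, the symbol of $\chi^{\rm loc}_\omega$. Put $\mathsf v=\alpha\hat v_1$ and
$$
p=\mathsf v^{-1}+\chi_0,\qquad W_0=p^{-1},\qquad L=\log p .
$$

**Proposition 4.5.** *Up to a negligible error,*
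$$
E_{\rm ring}[v_1]=\langle\!\langle\log(1+\mathsf v\chi_0)-\mathsf v\chi_0\rangle\!\rangle+\langle\!\langle(W_0-\mathsf v)\bar\chi_2\rangle\!\rangle+\tfrac1{24}\langle\!\langle|\nabla_XL|^2\Delta_qL\rangle\!\rangle .
$$
*The first term is local, and its density has derivative $O^*(\alpha^2)$.*

**Proof:** The last assertion follows from (A.7). By (1.4) we may replace $\chi^P$ by $\chi$. By (4.1) and (A.7), frequencies $|\omega|>\kappa^{-1}$ are negligible on both sides.

*Step 1: the Weyl calculus.* Let $\chi_0^w$ be the Weyl quantization of $\chi_0$; only $|q|\le q_0$ matters. Put $\langle q\rangle=|q|+m$ and $\mathfrak m=\alpha/(\langle q\rangle^2+\omega^2)$. We use the calculus of [Hö, §18.5] for the metric $\epsilon^2dX^2+\langle q\rangle^{-2}dq^2$. Each order of the composition formula gains a factor $\epsilon/\langle q\rangle\le\kappa^{\theta/4}$.

By Proposition A.2, $\mathsf v\chi_0$ is a symbol of weight $\mathfrak m$. Moreover, for $0\le t\le1$,
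$$
1+t\mathsf v\chi_0\ge c\kappa^{2\sigma}(1+t\mathfrak m).
$$
For $\omega\ne0$ this holds because $\mathfrak m\le C\kappa^{-2\sigma}$. For $\omega=0$ it holds because $\chi_0\ge c$.

Since $\sigma\ll\theta$, the parametrix construction applies to
$$
W_t=\mathsf v^{1/2}(1+t\mathsf v^{1/2}\chi_0^w\mathsf v^{1/2})^{-1}\mathsf v^{1/2}.
$$
With $p_t=\mathsf v^{-1}+t\chi_0$ and $L_t=\log p_t$, its symbol is
$$
\frac1{p_t}-\frac{\{L_t,L_t\}_2}{8p_t},\qquad\{F,F'\}_2:=F_{XX}:F'_{qq}-2F_{Xq}:F'_{qX}+F_{qq}:F'_{XX},
$$
up to a remainder of weight $\kappa^{-C\sigma}\alpha\epsilon^3\langle q\rangle^{-5}(1+t\mathfrak m)^{-1}$. To check the formula, solve $p_t\#W_t=1$. The first-order term vanishes, and $\{e^L,e^{-L}\}_2=-\{L,L\}_2$. All terms extend smoothly to the set where $\mathsf v=0$.

Now integrate $\partial_t\operatorname{Tr}\log(1+t\mathsf v\chi_0^w)=\operatorname{Tr}\chi_0^wW_t$ over $t$. By Poisson summation, replacing momentum sums by integrals gives an error of the same weight as the remainder. The total error is at most
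$$
C\kappa^{-C\sigma}\epsilon^3\langle\!\langle\langle q\rangle^{-3}\log(1+\mathfrak m)1_{|q|\le q_0}\rangle\!\rangle\le C\kappa^{1-C\sigma}\epsilon^3V|\log\kappa|^2,
$$
which is negligible. Since $L_t$ is radial in $q$, the angular average of $\{L_t,L_t\}_2$ is $\frac23(\Delta_XL_t\,\Delta_qL_t-|\nabla_X\nabla_qL_t|^2)$. Integration by parts then shows that
$$
-\frac18\iint\partial_tL_t\,\{L_t,L_t\}_2=\frac1{24}\,\partial_t\iint|\nabla_XL_t|^2\Delta_qL_t .
$$
So $\chi_0^w$ produces the first and the third term of the claim.

*Step 2: the correction to the response.* Let $\chi'$ be the compression of $\chi_\omega-\chi_0^w$ to momenta $|q|\le q_0$. By Proposition A.3, $\|\chi'\|\le C\epsilon^2\varpi^{-2}$. Here $\varpi=\min\{|\omega|,1\}$ for $\omega\ne0$, and $\varpi=1$ for $\omega=0$. In particular $\|\mathsf v\|\|\chi'\|\ll1$.

Adding $\chi'$ therefore changes the summand of $E_{\rm ring}$ by
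$$
\operatorname{Tr}(W_1-\mathsf v)\chi'+O(\|\mathsf v\|_2^2\|\chi'\|^2).
$$
As $\|\mathsf v\|_2^2\le C\alpha^2V/m$, the quadratic errors sum to $O(V\alpha^2\epsilon^4\beta^3/m)$.

The operator $W_1-\mathsf v=-W_1\chi_0^w\mathsf v$ has symbol $W_0-\mathsf v$, up to a remainder of weight $\kappa^{-C\sigma}\alpha\mathfrak m\epsilon\langle q\rangle^{-3}$. Bounding this remainder in trace norm gives the total error $O(\kappa^{-C\sigma}V\alpha^2\epsilon^3(\beta^3+Tm^{-2})|\log\kappa|)$. The periodic images of the kernel contribute less.

Finally, $\int|W_0-\mathsf v|\,dq\le C\alpha^2/(m+|\omega|)$. By Proposition A.3, we may thus replace the symbol of $\chi'$ by that of $\chi^{(2)}_\omega$, with an error $O(V\alpha^2(\epsilon^2\beta+\epsilon^4\beta^4))$. Each of these three errors is negligible. ∎

### 4.5 Proof of Theorem 4.1

By Propositions 4.2–4.5, it remains to prove that
$$
\mathcal G_1+\mathcal G_2=\frac{\alpha B}{\pi^4}\int_\Lambda|\nabla k|^2+o(\alpha\ell),
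$$
where
$$
\mathcal G_1=\langle\!\langle(W_0+\alpha\hat v_2-\alpha\hat v_{\rm near})\bar\chi_2\rangle\!\rangle,\qquad\mathcal G_2=\tfrac1{24}\langle\!\langle|\nabla_XL|^2\Delta_qL\rangle\!\rangle .
$$
Let $y=|\omega|/(k|q|)$ and $\mathcal R(y)=1-y\arctan(1/y)$. We have
$$
\mathcal R''=\frac2{(1+y^2)^2},\qquad z:=1-\frac{y\mathcal R'}{\mathcal R}=\frac1{(1+y^2)\mathcal R}.
$$
Under the substitution $y=\cot t$, this is the function $z$ of (1.2).

#### Evaluation of $\mathcal G_1$

Taking the Fourier transform of (A.5) gives
$$
\bar\chi_2=-\frac{2}{\pi^2kq^2}\Big(\Big(\frac{g_2}{72}-\frac{g_1}6\Big)\Delta U+\frac{2g_1-g_2}8|\nabla k|^2\Big),\qquad g_1=\frac{y^2}{(1+y^2)^2},\quad g_2=\frac{y^2(3y^2-1)}{(1+y^2)^3}.
$$
Here $\int_0^\infty g_1=\pi/4$, $\int_0^\infty g_2=\pi/2$ and $2g_1-g_2=(yg_1)'$. Consequently $\int d\omega\,\bar\chi_2$ is a multiple of $\Delta U/|q|$, and its integral over $X$ vanishes. The corresponding Riemann sum is therefore $O(V\epsilon^2T/q^2)$.

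It follows that we may replace $\hat v_{\rm near}$ by $4\pi/(q^2+\alpha)$. Indeed, both are independent of $X$ and $\omega$ and are bounded by $C/(q^2+\alpha)$, so the error is $O(\alpha\ell\,T/\kappa)$.

Now measure $q$ and $\omega$ in units of $\kappa$. By Proposition A.2, the factor multiplying $\bar\chi_2$ converges to
$$
\frac{4\pi}{q^2+4k\mathcal R/\pi}-\frac{4\pi}{q^2+1},
$$
and it is bounded by $C\min\{q^{-4},q^{-2},1+\omega^2q^{-2}\}$. Also $|\bar\chi_2|\le C(\epsilon/\kappa)^2(q^2+\omega^2)^{-1}$. The frequency spacing is now $2\pi\kappa^\sigma\to0$, and dominated convergence applies. Integrating over $q$ at fixed $y$, we find
$$
\mathcal G_1=\frac\alpha{\pi^4}\int_\Lambda\int_0^\infty\Big(\Big(\frac{g_2}{72}-\frac{g_1}6\Big)\Delta U+\frac{(yg_1)'}8|\nabla k|^2\Big)\log\frac{4k\mathcal R}\pi\,dy+o(\alpha\ell).
$$
Use $\int\Delta U\log k=-\int|\nabla k|^2$, and integrate by parts in $y$. This gives
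$$
\mathcal G_1=\frac\alpha{\pi^4}\Big(\frac{5\pi}{144}+\frac18\int_0^{\pi/2}(z-1)\cos^2t\,dt\Big)\int_\Lambda|\nabla k|^2+o(\alpha\ell).\tag{4.2}
$$

#### Evaluation of $\mathcal G_2$

The region $|q|\ge q_0/2$ contributes $O(\alpha^2\ell)$. In the rest, with the same units as before, (A.7) gives $|\partial_kL|\le C(1+q^2+\omega^2)^{-1}$ and $|\Delta_qL|\le Cq^{-2}$. Dominated convergence thus allows us to replace $L$ by $\log(q^2+4k\mathcal R/\pi)$. Substituting $q^2=4k\mathcal Rs/\pi$, we obtain
$$
\mathcal G_2=\frac\alpha{48\pi^4}\int_\Lambda|\nabla k|^2\int_0^\infty\mathcal Rz^2\int_0^\infty\Big(\frac{6s+y^2\mathcal R''/\mathcal R}{(1+s)^3}-\frac{(2s+z-1)^2}{(1+s)^4}\Big)ds\,dy+o(\alpha\ell).
$$
The integral over $s$ equals $2+z\cos^2t-z^2/3$, and $\mathcal Rz\,dy=-dt$. Hence
$$
\mathcal G_2=\frac\alpha{48\pi^4}\int_0^{\pi/2}\Big(2z+z^2\cos^2t-\frac{z^3}3\Big)dt\int_\Lambda|\nabla k|^2+o(\alpha\ell).\tag{4.3}
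$$
Since $\frac{5\pi}{144}-\frac\pi{32}=\frac\pi{288}$, the sum of (4.2) and (4.3) gives the constant (1.2). ∎

## 5 Fixing the Density

In this section we pass from potentials to densities. Let $\rho_T(U)$ and $p_T(U)$ be the density and the pressure of the ideal gas at chemical potential $U$. By (A.4),
$$
\rho_\gamma=\rho_T(U)+\rho_2+O(\epsilon^4),\qquad\rho_2=\frac{\Delta U}{12}\rho_T''(U)+\frac{|\nabla U|^2}{24}\rho_T'''(U).\tag{5.1}
$$
Given $\rho$, define $U_0$ by $\rho_T(U_0)=\rho$. We choose an admissible $U$ with
$$
U=U_0-\rho_2[U_0]/\rho_T'(U_0)+O(\epsilon^4).
$$
To obtain it, replace $\rho_T$ in this formula by its Sommerfeld expansion, truncated with an error $O(T^6)$. That expansion is an algebraic function of $U$, so the result is admissible. Then $\rho_\gamma=\rho+O(\epsilon^4)$.

**Theorem 5.1.** *For this choice of $U$,*
$$
\mathcal F[\rho]-\alpha D(\rho)=\Omega_0+\int U\rho+E_{\rm x}[v]+E_{\rm ring}[v]+E_{\rm ex}+O(\kappa).
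$$

Let $\mathcal E(\Gamma)=\operatorname{Tr}\mathbb H\Gamma+T\operatorname{Tr}\Gamma\log\Gamma$, and let $\Gamma_\gamma$ be the quasi-free state with one-body density matrix $\gamma$. We first show that small changes of the density are cheap.

**Proposition 5.2.** *Suppose that $\|\rho''-\rho\|_{L^2}\le C\kappa^{1/2+c}$ and $\|\rho''\|_{H^j}\le C_j\kappa^{-5}E^j$ for all $j$. Then there is a state $\Gamma''$ with density $\rho''$ and $\mathcal E(\Gamma'')\le\mathcal E(\Gamma_\gamma)+O^*(\kappa)$.*

**Proof:** By (5.1) we can choose $\mu$ with $|\mu|\le C\kappa^{1/2+c}V^{-1/2}$ such that $\gamma_\mu=(1+e^{\beta(h-\mu)})^{-1}$ has trace $\int\rho''$. By (1.3), $|\partial_\mu\gamma_\mu(x,y)|\le C$. Together with (A.3), this shows that passing from $\gamma$ to $\gamma_\mu$ changes $\mathcal E$ by $O^*(\mu^2V+\alpha|\mu|V)=O^*(\kappa)$.

Let $\varsigma=\rho''-\rho_{\gamma_\mu}$. Interpolation between $L^2$ and $H^j$, with $j$ large, gives $\|\varsigma\|_{H^4}+\|\rho_{\gamma_\mu}-\rho\|_{H^4}\le C\kappa^{1/2}$. Following Moser [Mo], let $\Phi=\mathrm{id}+\xi$ be the time-one flow of
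$$
-(\rho_{\gamma_\mu}+t\varsigma)^{-1}\nabla\Delta^{-1}\varsigma .
$$
It transports $\rho_{\gamma_\mu}$ to $\rho''$. We have $\|\nabla\Delta^{-1}\varsigma\|_{L^2}\le C\ell\|\varsigma\|_{L^2}$, $\|\nabla\Delta^{-1}\varsigma\|_{L^\infty}\lesssim1$ and $|\nabla\rho|\le C\epsilon$. Therefore
$$
\|\nabla\xi\|_{H^1}+\|\nabla\xi\|_{L^\infty}+\epsilon\|\xi\|_{L^2}\lesssim\kappa^{1/2}.
$$

Let $\gamma''$ be the conjugate of $\gamma_\mu$ by the unitary change of variables $\Phi$, and let $\Gamma''=\Gamma_{\gamma''}$. The entropy is unchanged. In $\operatorname{Tr}h\gamma''$, the term linear in $\xi$ vanishes because $[h,\gamma_\mu]=0$. The particle density and the kinetic energy density of $\gamma_\mu$ are bounded, so the rest is at most
$$
C\int\big(|\nabla\xi|^2+|\nabla^2\xi|^2+\epsilon^2|\xi|^2\big)\lesssim\kappa .
$$
The terms $\int w\rho''$ and $\alpha D(\rho''-\rho_\gamma)$ also change by $O^*(\kappa)$. Finally,
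$$
|v(\Phi x-\Phi y)-v(x-y)|\le\frac Cr\int_0^1|\nabla\xi(x+t(y-x))|\,dt .
$$
By (A.3), the exchange energy therefore changes by at most $C\alpha V^{1/2}\|\nabla\xi\|_{L^2}\lesssim\kappa$. ∎

**Proof of Theorem 5.1:** By the definition of $\mathbb H$,
$$
\inf_{\rho_\Gamma=\rho}\mathcal E(\Gamma)=\mathcal F[\rho]-\alpha D(\rho)+\int(w-U)\rho+\alpha D(\rho-\rho_\gamma),
$$
and the last term is $O(\kappa)$. The left side is at least $\Omega(\mathbb H)$. Theorems 2.1 and 3.1 thus give the lower bound.

For the upper bound, let $\Gamma'$ be the Gibbs state of $\mathbb H_P$, with density $\rho'$. By Theorem 2.1, $\|\rho'-\rho\|_{L^2}\le C\kappa^{1/2+c}$. Put $s=\kappa^{c/2}$ and define $\rho''$ by $\rho=(1-s)\rho'+s\rho''$. Unit vectors in $\operatorname{Ran}P$ have $H^j$ norm at most $C_jE^{j/2}$, so Proposition 5.2 applies to $\rho''$.

The state $(1-s)\Gamma'+s\Gamma''$ has density exactly $\rho$. By Theorem 2.1, $\mathcal E(\Gamma_\gamma)\le\Omega(\mathbb H_P)+O^*(\kappa)$. Since $\mathcal E$ is convex, the mixture has $\mathcal E\le\Omega(\mathbb H_P)+O^*(s\kappa)$. ∎

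### 5.1 Proof of Theorem 1.2

Integrating (5.1) along the potentials $1+t(U-1)$ gives
$$
\Omega_0=-\int p_T(U)+\frac1{24}\int\rho_T''(U)|\nabla U|^2+O(\epsilon^4V).
$$
We have $\rho_T=k^3/(3\pi^2)+O(T^2)$, also for the derivatives in $U$, and $U-U_0=O(\epsilon^2)$. Hence
$$
\Omega_0+\int U\rho=\int\big(U_0\rho-p_T(U_0)\big)+\frac1{72}\int\frac{|\nabla\rho|^2}\rho+O(T^2\ell).\tag{5.2}
$$
The error is negligible because $T^2\ll\alpha$.

By Theorem 4.1, up to negligible errors,
$$
\int\big(\mathsf e(U)-\mathsf e(U_0)\big)=\frac\alpha\pi\int k\rho_2=\frac\alpha{\pi^3}\int\Big(\frac{\Delta U}{12}-\frac{|\nabla k|^2}{24}\Big)=-\frac\alpha{24\pi^3}\int|\nabla k|^2 .
$$
Define $\tilde f(\rho)=U_0\rho-p_T(U_0)+\mathsf e(U_0)$. Theorems 4.1 and 5.1 now give
$$
\mathcal F[\rho]-\alpha D(\rho)=\int\tilde f(\rho)+\frac1{72}\int\frac{|\nabla\rho|^2}\rho+\frac\alpha{\pi^4}\Big(B-\frac{7\pi}{144}\Big)\int|\nabla k|^2+o(\alpha\ell).
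$$
This applies in particular to the constant densities in the range of $n$, uniformly. So $f=\tilde f+o(\alpha\epsilon^2)$ on that range. Finally,
$$
|\nabla k|^2=\tfrac19(3\pi^2)^{2/3}\,|\nabla\rho|^2\rho^{-4/3}+o(\epsilon^2),
$$
which turns $B$ into $C_{\rm c}$ and $-7\pi/144$ into $C_{\rm x}$. This proves Theorem 1.2.

Without interaction, the proof of Theorem 5.1 applies with $w=0$ and $\Gamma'=\Gamma_\gamma$. It gives $\mathcal F_0[\rho]=\Omega_0+\int U\rho+O(\kappa)$. Corollary 1.3 then follows from (5.2). ∎

## A Appendix

### A.1 The Resolvent Kernel

For $\nu\ge\pi T$ let $R_\nu=(h-i\nu)^{-1}$ and $k_\nu=(2U(X)+2i\nu)^{1/2}$, with $\operatorname{Im}k_\nu>0$. Then $R^{\rm loc}_\nu=e^{ik_\nu r}/(2\pi r)$. We write $U_{\hat r\hat r}=(\hat r\cdot\nabla)^2U$.

**Proposition A.1.** *Let $N$ be given. Up to a pointwise error $O((\epsilon/|k_\nu|)^N)$, the kernel of $R_\nu$ vanishes for $\epsilon r\ge c$, and for $\epsilon r\le c$ it equals $e^{iS}A/(2\pi r)$. Here*
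$$
S=k_\nu r+\frac{\epsilon^2r^3}{k_\nu}s,\qquad A=1+\frac{\epsilon^2r^2}{k_\nu^2}a_0+\sum_{j=1}^J\frac{\epsilon^{2j}}{k_\nu^{2j+2}}\,a_j\,\pi_j(S).\tag{A.1}
$$
*The $\pi_j$ are polynomials of degree $j$ without constant term. The functions $s,a_j$ depend smoothly on $(\epsilon X,\epsilon r,\hat r,\nu)$, with uniform bounds. They are even in $\epsilon r$, and $s,a_0$ are real at $\nu=0$. Moreover $\operatorname{Im}S\ge\frac12r\operatorname{Im}k_\nu$.*

*The term of order $\epsilon^2$ in the Taylor expansion at fixed $r$ is $\mathcal DR_\nu^{\rm loc}$, where*
$$
\mathcal D=\frac{r^2U_{\hat r\hat r}}{24}\,\partial_U+\frac{\Delta U}{12}\,\partial_U^2+\frac{|\nabla U|^2}{24}\,\partial_U^3 .\tag{A.2}
$$

**Proof:** For the metric $\mathfrak g=k_\nu(x)^2dx^2$, conformal covariance gives
$$
-\Delta-k_\nu^2=k_\nu^{5/2}\,(-\Delta_{\mathfrak g}+\mathcal V-1)\,k_\nu^{-1/2},\qquad\mathcal V=O(\epsilon^2|k_\nu|^{-4}).
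$$
We apply the Hadamard construction [Hö, §17.4]. It expands the kernel in the functions $(-\Delta-1)^{-j-1}(S)$ of the geodesic distance $S$. In three dimensions these are $e^{iS}/(4\pi S)$ for $j=0$, and $e^{iS}$ times a polynomial of degree $j-1$ otherwise.

The squared distance and the coefficients are obtained by solving ordinary differential equations with analytic coefficients. The construction therefore applies to the complex metric $\mathfrak g$. It is uniform in $\nu$, because the functions $(\tilde U+i\nu)/(1+i\nu)$ are holomorphic, bounded and bounded away from zero in a fixed strip. This gives (A.1).

Evenness follows from the symmetry in $x$ and $y$. The bound on $\operatorname{Im}S$ holds for small $c$ since $s$ is real at $\nu=0$. After cutting off at $\epsilon r\sim c$, the error in the equation is $O((\epsilon/|k_\nu|)^{J-2})$, because $T/\epsilon$ is a negative power of $\kappa$. Applying $R_\nu$ loses only a fixed power of $\kappa$, so a large $J$ gives the stated error.

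The Taylor coefficients are those of the Born series. By the Feynman–Kac formula, the heat kernel at time $t$ is, to second order, the local one times
$$
1+\frac{t\,r^2U_{\hat r\hat r}}{24}+\frac{t^2\Delta U}{12}+\frac{t^3|\nabla U|^2}{24}.
$$
Under the Laplace transform $t$ becomes $\partial_U$, which proves (A.2). ∎

For $\nu\in\pi T(2\mathbb Z+1)$ put $R_{-\nu}=\overline{R_\nu}$. Then $G_+(\tau)=T\sum_\nu e^{-i\nu\tau}R_\nu$ and $G_-(\tau)=G_+(\beta-\tau)$. By (A.1), for $\nu>0$ and up to the error of Proposition A.1,
$$
|R_\nu-R^{\rm loc}_\nu|\le C\epsilon^2(1+r)^2|k_\nu|^{-3}e^{-cr\operatorname{Im}k_\nu},
$$
which is summable in $\nu$. We conclude that, uniformly in $\tau$,
$$
|G_\pm-G_\pm^{\rm loc}|\le C\epsilon^2(1+r)^2,\qquad|G_\pm|\le Cr^{-2}\quad(r\ge1).\tag{A.3}
$$
Expanding one order further gives, for $r\le\kappa^{-1/2}$,
$$
\gamma=(1+\mathcal D)\gamma^{\rm loc}+O(\epsilon^4(1+r)^6).\tag{A.4}
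$$

### A.2 Spectral Sum Estimates

By Proposition A.1, $\operatorname{Im}R_\nu(x,x)\le C$ for $\pi T\le\nu\le\pi$. This gives the first bound in (1.3). The second follows from the heat kernel bound.

For $|q|\le2$, elliptic regularity gives $\|(h+C)^Ne_qP_0\|\le C_N$. Hence $\|Qe_qP_0\|\le C_NE^{-N}$, which is the first bound in (1.4).

For the second we may assume $|q|\le1$. If $\lambda_i=-d<0$, then $\|(h-\lambda_i)e_q\varphi_i\|\le C|q|$, and so
$$
\langle e_q\varphi_i,(1-\gamma)e_q\varphi_i\rangle\le C\min\{1,q^2/d^2\}+e^{-\beta d/2}.
$$
By (1.3), the sum over these $i$ is $O(V(|q|+T))$. The states with $\lambda_i\ge0$ contribute $O(TV)$. Finally $T\lesssim|q|$, because $|q|\ge\epsilon$.

### A.3 The Response Function

Define
$$
\chi^{(2)}_\omega=-\frac{|\omega|}{4\pi^3}e^{-|\omega|r/k}\Big(a+b\,\frac{|\omega|r}k\Big),\qquad a=-\frac{\Delta U}{6k^2}+\frac{|\nabla U|^2}{4k^4},\quad b=\frac{U_{\hat r\hat r}}{24k^2}-\frac{|\nabla U|^2}{8k^4}.\tag{A.5}
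$$
Comparing (A.1) with (A.2), we find at $\nu=0$ that
$$
S=kr+\frac{r^3}{24}\Big(\frac{U_{\hat r\hat r}}k-\frac{|\nabla U|^2}{k^3}\Big)+O(\epsilon^4r^5),\qquad A=1+\frac{ar^2}2+O(\epsilon^2r+\epsilon^4r^4).
$$
Let $\nu,\nu'>0$ with $\omega=\nu+\nu'\le1$. The exponent of $R_\nu\overline{R_{\nu'}}$ is $-\omega\,\partial_US$ to first order in the frequencies, and there are $\omega/(2\pi T)$ such pairs. Therefore
$$
-2T\sum_{\nu+\nu'=\omega}\big(R_\nu\overline{R_{\nu'}}-R^{\rm loc}_\nu\overline{R^{\rm loc}_{\nu'}}\big)=\chi^{(2)}_\omega+O\big(\omega\epsilon^2(r^{-1}+\epsilon^2r^2)e^{-c\omega r}\big).\tag{A.6}
$$

**Proposition A.2.** *For $|q|\le2q_0$,*
$$
c\,\frac{q^2}{q^2+\omega^2}\le\chi_0\le C\frac{q^2}{q^2+\omega^2},\qquad|\partial_U^i\partial_q^j\chi_0|\le C_{ij}|q|^{-j}\chi_0 .\tag{A.7}
$$
*Near $q=0$, $\chi_0$ is smooth on the scale $\varpi$. Moreover $\chi_0(U,\kappa q,\kappa\omega)\to k\mathcal R(y)/\pi^2$ for $q\neq0$, together with its derivatives in $U$ and $q$.*

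**Proof:** At $T=0$, integrating over the transverse momenta and then by parts gives
$$
\chi_0=\frac1{2\pi^2}\operatorname{Re}\int_{-1/2}^{1/2}dt\int_{-k}^k\frac{s\,ds}{s+t|q|+i|\omega|/|q|}.
$$
For $|q|\le k$ this is a positive smooth function of $k$, $q^2$ and $|\omega|/|q|\ge0$. It has a convergent expansion in $q^2/\omega^2$ when this ratio is small, and its value at $q^2=0$ is $k\mathcal R/\pi^2$. All claims follow. At temperature $T$ we average this expression in $U$ against a probability density of width $T$ with exponential tails, which preserves them. ∎

**Proposition A.3.** *On momenta $|q|\le q_0$, the operator $\chi_\omega-\chi_0^w$ has norm $O(\epsilon^2\varpi^{-2})$. Its Weyl symbol differs from that of $\chi^{(2)}_\omega$ by $O(\epsilon^2\varpi^{-1}+\epsilon^4\varpi^{-4})$.*

**Proof:** We have $\chi_\omega=-2T\sum_\nu R_\nu R_{\nu-\omega}$ as a pointwise product of kernels, and likewise for the local version. If one of the two frequencies has modulus at least $\frac12$, the difference decays exponentially on the unit scale. By the pointwise bound of Appendix A.1, these terms together contribute $O(\epsilon^2)$ to the norm and to the symbol. Small frequencies of opposite sign are covered by (A.6) and Schur's test.

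For small frequencies of equal sign, compute the symbol in polar coordinates. The phase $S_\nu+S_{\nu'}-rq\cdot\hat r$ has radial derivative bounded away from zero, and each radial derivative of the amplitude gains a factor $\epsilon$. Repeated integration by parts leaves only boundary terms at $r=0$. By (A.1), these differ from the local ones by $O(\epsilon^2)$, also after differentiation in $\epsilon X$. Expanding the symbol in a Fourier series in $X$ gives the same bound for the norm. ∎

### A.4 The Exchange Potential

**Proposition A.4.** *The operator $\Sigma$ of (2.3) obeys $|\operatorname{Tr}K(\Sigma)^2|\lesssim\kappa^{2\eta}$.*

**Proof:** For time-independent $b$, (2.4) gives $-\operatorname{Tr}K(b)^2=\beta\sum_{i,j}\varkappa_{ij}|b_{ij}|^2$, with
$$
\varkappa_{ij}=\frac{\gamma_i-\gamma_j}{\lambda_j-\lambda_i}\le\frac C{|\lambda_i|+|\lambda_j|+T}.
$$
By (1.3) the sum is $O^*(\beta V\|b\|^2)$. We may thus change $\Sigma$ by $O(\alpha\kappa^\eta)$ in norm.

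Now $\Sigma=P(w-\mathsf X)P$, where $\mathsf X$ has kernel $\alpha v\gamma$. Multiplying $\hat v$ by $1-\zeta(q/\kappa^\eta)$ is such a change. By (A.3), so is the subsequent replacement of $\gamma$ by $\gamma^{\rm loc}$.

We obtain a Weyl operator $\mathsf B$ whose symbol is radial in the momentum $p$, and whose derivatives of bounded order in $U$ and $p$ are $O(\alpha\kappa^{-C\eta})$. On $|p|=k$ the symbol is $O(\alpha\kappa^\eta)$, since
$$
\int_{|p'|\le k}\frac{4\pi}{|p-p'|^2}\,\frac{dp'}{(2\pi)^3}=\frac k\pi\qquad(|p|=k).
$$
Dividing the symbol by $p^2/2-U$, we get $\mathsf B=\mathsf B'h+O(\alpha\kappa^\eta)$ with $\|\mathsf B'\|\le C\alpha\kappa^{-C\eta}$. Thus, for $s=\kappa^{1/4}$,
$$
\|\mathsf B\,1(|h|\le s)\|\le C\alpha\kappa^\eta,\qquad\|[h,\mathsf B]P\|\lesssim\alpha\epsilon\kappa^{-C\eta}.
$$

By the first bound, the pairs with $\min\{|\lambda_i|,|\lambda_j|\}\le s$ contribute $O^*(\beta V\alpha^2\kappa^{2\eta})=O^*(\kappa^{2\eta})$. Among the other pairs, those of equal sign have exponentially small $\varkappa_{ij}$. By the second bound, those of opposite sign contribute $O^*(\epsilon^2s^{-3}\kappa^{-C\eta})$, which is smaller. ∎
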